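\documentclass[a4paper,final]{scrartcl}

\usepackage{lmodern}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\psep}{\mathrm{psep}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\os}[1]{\left\{#1\right\}}

\begin{document}

\title{The State Complexity of Separating Words Is Superlogarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
  \noindent
  {\sffamily\normalsize\bfseries{Abstract.}} \
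  For any two distinct binary words of length $n$, some DFA accepts one and rejects the other.
  The separating words problem, posed by Goral\v{c}\'ik and Koubek in 1986, asks how many states such a DFA needs in the worst case.
  The known lower bound is $\Omega(\log n)$, and it has been conjectured to be tight.
  We disprove this conjecture by showing that $\Omega(\log n \log\log n)$ states are necessary.
  Equivalently, the semigroup of all transformations of $k$ points satisfies a nontrivial identity of length $2^{\Oh(k/\log k)}$.
  The main step is the construction of a single injective morphism, with images of length $2^{\Oh(k^{2/3}\log k)}$, under which every DFA with $k$ states behaves like a permutation automaton.
\end{abstract}

\section{Introduction}

Perhaps the simplest task that can be asked of a finite automaton is to tell two given words apart.
Its cost is usually measured in one of two essentially equivalent ways:
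\begin{enumerate}
  \item By the least number $\sep(n)$ such that, for any two distinct binary words of length~$n$, some DFA with at most $\sep(n)$ states accepts exactly one of them.
  \item By the least length of two distinct binary words that induce the same map in every DFA with $k$ states. Such a pair is an \emph{identity} of the semigroup $T_k$ of all transformations of $k$ points.
\end{enumerate}
Short identities give lower bounds on $\sep(n)$. Determining the growth of $\sep(n)$ is known as the \emph{separating words problem}~\cite{GK86}; see~\cite{DESW11} for a survey.

Our starting point is the work of Fleischer and Shallit~\cite{FS20}, who determined how many states it takes to single out the smallest word of each length in a regular language, and to compute successors.
Their lower bounds come from cycles of different prime lengths, and their upper bounds use the fact that disjoint cycles have to share the available states.
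We apply the same two observations to the more primitive task of distinguishing one word from another of the same length.

Upper bounds on $\sep(n)$ have been improved repeatedly.
Goral\v{c}\'ik and Koubek~\cite{GK86} proved $\sep(n) = o(n)$. Up to logarithmic factors, Robson~\cite{Robson89} obtained $n^{2/5}$, Chase~\cite{Chase21} obtained $n^{1/3}$, and Bathie~\cite{Bathie26b} recently obtained $n^{1/4}$.
The lower bound has stayed at $\Omega(\log n)$. It follows from the fact that $a^{k-1}$ and $a^{k-1+\lcm(1,\dots,k)}$ act in the same way on $k$ states~\cite{DESW11}.
Bulatov, Karpova, Shur and Startsev~\cite{BKSS17} found somewhat shorter identities of $T_k$ for infinitely many~$k$, but their length is still exponential in~$k$.
It has been conjectured that $\Oh(\log n)$ states always suffice; see, e.g., the discussion in~\cite{Bathie26a}.

We prove that this conjecture is false: $\sep(n) = \Omega(\log n \log\log n)$.
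To our knowledge, this is the first superlogarithmic lower bound for the problem.

More tools are available for \emph{permutation automata}, in which every letter permutes the states.
For these, the logarithmic lower bound was improved by a constant factor in~\cite{BKSS17}, and the corresponding positive identities of symmetric groups were studied further by Karpova and Shur~\cite{KS21}.
In Section~\ref{sec:separating} we construct such identities of length $2^{\Oh(k/\log k)}$, using a recursion that goes back to Mal'cev~\cite{Malcev53}.
That argument is short, and we do not claim priority for the existence of subexponential identities in the group case.
However, it relies on cancellation and says nothing about automata that can merge states.

Our main contribution, in Section~\ref{sec:reduction}, removes this restriction.
We show that every lower bound for permutation automata carries over to arbitrary DFA, at the price of a factor $2^{\Oh(k^{2/3}\log k)}$ in the length of the words.
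The natural approach is to insert a word that performs all possible merges in advance, but a word that does this in every DFA has exponential length.
We therefore first replace the letters by powers that have only a few nontrivial cycles, all of them long.
Over these new letters, a random word of subexponential length performs all possible merges.
Two ingredients of the proof come from the theory of synchronizing automata.
Weighting states by a Perron eigenvector is due to Friedman~\cite{Friedman90}, and the use of irreducible cyclotomic polynomials for cycles of prime length follows Pin~\cite{Pin78} and Steinberg~\cite{Steinberg11}.

If inverses of letters are allowed, much shorter identities of symmetric groups are known~\cite{KT16}. These do not yield pairs of words over the input alphabet.

\section{Preliminaries}

This section fixes our terminology and states the two classical results that we use.
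Throughout, $k$ is a sufficiently large integer, all implied constants are absolute, and $\log$ is the binary logarithm.

\paragraph{Words and Finite Automata.}
Let $\Sigma = \os{a, b}$.
In a \emph{deterministic finite automaton} (DFA) with state set $Q$ and initial state $q_0$, we write $q \cdot w$ for the state reached from $q$ by reading $w$, and we extend this notation to sets of states.
The DFA \emph{separates} $u$ and $v$ if $q_0 \cdot u \ne q_0 \cdot v$. This is the case exactly if the accepting states can be chosen such that one of the two words is accepted and the other is not.
Thus, $\sep(n)$ is the least $k$ such that any two distinct words in $\Sigma^n$ are separated by a DFA with at most $k$ states.
We define $\psep(n)$ in the same way, using permutation automata only.

A set $C$ of states is \emph{closed} if every letter maps it into itself.
A \emph{sink component} is a minimal nonempty closed set.
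Distinct sink components are disjoint, any two states of a sink component are reachable from each other, and some sink component is reachable from every state.

Two states $q, q'$ are \emph{mergeable} if $q \cdot v = q' \cdot v$ for some word $v$.
A word $w$ \emph{settles} a closed set $C$ if no two distinct states of $C \cdot w$ are mergeable.
In this case, every word $uwv$ settles $C$ as well. Indeed, $C \cdot uw \subseteq C \cdot w$, and two distinct mergeable states of $C \cdot uwv$ would have distinct mergeable preimages in $C \cdot uw$.

\paragraph{Maps and Matrices.}
For an automaton with state set $I$, we let words act on row vectors in $\Q^I$ by $\delta_q w = \delta_{q \cdot w}$, where $\delta_q$ is the unit vector of the state $q$.
In this way, words are viewed as matrices. Their action preserves the sum of the entries of a vector.
We write $\norm{\cdot}$ for the Euclidean norm.

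We use the Perron--Frobenius theorem in the following form.
If a nonnegative irreducible matrix has all row sums equal to $D > 0$, then all its eigenvalues have modulus at most~$D$, the number $D$ is a simple root of its characteristic polynomial, and the corresponding left eigenspace is spanned by a vector with positive entries.

\paragraph{Prime Numbers.}
The letter $p$ always denotes a prime, and $\pi(x)$ is the number of primes up to $x$.
Chebyshev's estimates state that $\pi(x) = \Oh(x/\log x)$ and $\sum_{p \le x} \ln p = \Oh(x)$.
For $3 \le x \le k$, let
\begin{equation*}
  K(x) = \prod_{p \le x} p^{\lfloor \log_p k \rfloor}.
\end{equation*}
The primes $2$ and $3$ alone contribute more than $k^2/6$, so $k \le K(x) \le k^{\pi(x)}$.
If $1 \le \ell \le k$, then $\ell/\gcd(\ell, K(x))$ has no prime factor $p \le x$.

\section{Reducing Arbitrary Automata to Permutation Automata}
\label{sec:reduction}

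In this section, we construct two words that permute a common set of states in every DFA with at most $k$ states.
We use the parameters
\begin{equation*}
  y = \lceil k^{2/3} \rceil, \qquad s = \lfloor k/y \rfloor, \qquad t = 4s + 2.
\end{equation*}
A positive integer is \emph{rough} if it has no prime factor $p \le y$.
For a rough number $N$, an \emph{$N$-system} is a nonempty set $I$ of at most $k$ states on which two letters $c$ and $d$ act such that, as maps on $I$,
\begin{equation*}
  c^N = \mathrm{id} \qquad\text{and}\qquad d^{N+1} = d.
\end{equation*}
So $c$ is a permutation, whereas $d$ may merge states.
The length of every cycle of $c$ or $d$ divides $N$, and hence is either $1$ or larger than $y$.
Consequently, each of the two letters has at most $s$ nontrivial cycles.

Our first lemma finds such a system inside every DFA.
Let $K = K(y)$, and let $\psi \colon \os{c,d}^* \to \Sigma^*$ be the morphism given by
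\begin{equation*}
  \psi(c) = a^K \qquad\text{and}\qquad \psi(d) = (b\,a^K)^K.
\end{equation*}

\begin{lemma}
  Consider a DFA over $\Sigma$ whose state set $Q$ has at most $k$ elements, and let $I = Q \cdot a^K$.
  Then $\psi(c)$ and $\psi(d)$ map $Q$ into $I$, and their actions turn $I$ into an $N$-system for some rough $N \le k^{2s}$.
  \label{lem:system}
\end{lemma}
\begin{proof}
  Both words end with $a^K$, so they map $Q$ into $I$.
  Let $f$ be any map from $Q$ to itself.
  Since $K \ge k$, the image of $f^K$ is the set of states on cycles of $f$, and $f^K$ permutes this set.
  A cycle of $f$ of length $\ell$ splits into cycles of $f^K$ of length $\ell/\gcd(\ell, K)$, which is rough.
  In particular, $f^K$ has at most $s$ nontrivial cycles.

  We apply this to the maps induced by $a$ and by $b\,a^K$.
  Let $N$ be the least common multiple of all cycle lengths of $\psi(c)$ and $\psi(d)$.
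  Then $N$ is rough, $N \le k^{2s}$, and the $N$-th power of each of the two words fixes the image of that word pointwise.
  This gives both required equations on $I$.
\end{proof}

We now fix a rough number $N$ and study $N$-systems.
A \emph{step} is a word $d^j c^i$ with $1 \le i, j \le N$.
By the two defining equations, every word that begins with $d$ acts like a nonempty product of steps.
A \emph{block} is a product of at least one and at most $t$ steps.
We also need the matrices
\begin{equation*}
  A = \frac{1}{N} \sum_{i=1}^N c^i \qquad\text{and}\qquad B = \frac{1}{N} \sum_{j=1}^N d^j.
\end{equation*}
They satisfy $cA = Ac = A = A^2$ and $dB = Bd = B = B^2$, and $BA$ is the average of all steps.

The next lemma says that, as far as linear algebra is concerned, an $N$-system behaves as if it had only $\Oh(s)$ states.

\begin{lemma}
  Let $I$ be an $N$-system in which at most one state is fixed by both $c$ and~$d$. Then the following hold:
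  \begin{enumerate}[label=(\alph*)]
    \item\label{enum:rank} The rank of $BA$ is at most $2s+1$.
    \item\label{enum:span} For every $\nu \in \Q^I$ and every word $w$ that begins with $d$, the vector $\nu w$ is a linear combination of vectors $\nu u$ where $u$ is a block.
  \end{enumerate}
  \label{lem:span}
\end{lemma}
\begin{proof}
  The row $\delta_q B$ is the uniform distribution on the cycle of $d$ through $q \cdot d$.
  The nontrivial cycles of $d$ therefore account for at most $s$ different rows of $BA$.
  Every other row of $BA$ has the form $\delta_{q'} A$ with $q' \cdot d = q'$.
  This is the uniform distribution on the cycle of $c$ through $q'$, which is either one of at most $s$ nontrivial cycles or the common fixed point.
  This proves~\ref{enum:rank}.

  For $r \ge 1$, let $V_r$ be the span of all $\nu u$ where $u$ is a nonempty product of at most $r$ steps.
  Let $W_r$ be the span of all $\nu u d^j$ where $1 \le j \le N$ and $u$ is a possibly empty product of at most $r-1$ steps.
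  Then $V_r = \sum_{i=1}^N W_r c^i$ is invariant under $c$, the space $W_r$ is invariant under $d$, and $d^N$ is the identity on $W_r$.
  Moreover, $V_r A = W_r A$.
  Writing $1$ for the identity matrix, we obtain
  \begin{equation}
    V_r = V_r(1-A) + W_r A = V_r(1-A) + W_r(1-B)A + W_r BA.
    \label{eq:decomposition}
  \end{equation}
  We bound the number of strict inclusions in each of the three increasing chains
  \begin{equation*}
    \big(V_r(1-A)\big)_{r \ge 1}, \qquad \big(W_r(1-B)\big)_{r \ge 1}, \qquad \big(W_r BA\big)_{r \ge 1}.
  \end{equation*}

  The spaces in the first chain are invariant under $c$ and annihilated by $1 + c + \dots + c^{N-1}$.
  If two consecutive spaces differ, then $c$ acts on their nonzero quotient, and the minimal polynomial of this action divides $1 + X + \dots + X^{N-1}$.
  Since cyclotomic polynomials are irreducible over $\Q$, the minimal polynomial is a multiple of the $e$-th cyclotomic polynomial for some divisor $e > 1$ of $N$.
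  Its degree is thus at least $p - 1$ for a prime $p$ dividing~$e$, and $p - 1 \ge y$ because $N$ is rough.
  Hence, every strict inclusion raises the dimension by at least~$y$, and there are at most $s$ strict inclusions.

  The same argument applies to the second chain, with $d$ in place of $c$.
  By~\ref{enum:rank}, the third chain has at most $2s+1$ strict inclusions.
  So there is some $r \le 4s+2 = t$ such that none of the chains grows from $r$ to $r+1$.
  By~\eqref{eq:decomposition}, we have $V_{r+1} = V_r$.
  Then $V_r$ is invariant under all steps and contains $\nu w$ for every nonempty product $w$ of steps.
  This proves~\ref{enum:span}.
\end{proof}

A sink component of an $N$-system is itself an $N$-system.
It satisfies the hypothesis of Lemma~\ref{lem:span}, because a common fixed point of $c$ and $d$ forms a sink component on its own.
The rank bound allows us to equip it with stationary integer weights that are not too large.
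Let
\begin{equation*}
  M = (2N^2)^{2s+1}.
\end{equation*}

\begin{lemma}
  Let $C$ be a sink component of an $N$-system.
  Then there is a vector $\mu \in \Q^C$ with $\mu BA = \mu$ whose entries are positive integers of sum at most $M$.
  \label{lem:weights}
\end{lemma}
\begin{proof}
  We restrict all matrices to $C$. Let $D = N^2$, and let $G = D \cdot BA$ be the sum of all steps.
  This is a nonnegative integer matrix with row sums $D$.
  It is irreducible: for $q, q' \in C$, some word $v$ leads from $q \cdot d$ to $q'$, and $dv$ acts like a product of steps.

  Let $H$ be the row space of $G$. By Lemma~\ref{lem:span}, its dimension $\rho$ is at most $2s+1$.
  Let $f$ be the characteristic polynomial of the action of $G$ on $H$.
  Since $G$ maps all of $\Q^C$ into~$H$, the characteristic polynomial of $G$ is $X^{\abs{C} - \rho} f(X)$.
  Thus, $f$ is monic with integer coefficients.
  By the Perron--Frobenius theorem, $f(X) = (X - D)\, g(X)$, where $g$ is a monic integer polynomial of degree $\rho - 1$ whose roots are different from $D$ and have modulus at most $D$.

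  Choose any $q \in C$ and consider the integer vector $\mu = \delta_q\, G\, g(G)$.
  Since $\delta_q G \in H$, the Cayley--Hamilton theorem gives $\mu G - D\mu = \delta_q\, G f(G) = 0$.
  The entries of $\mu$ sum to $D\, g(D)$, and
  \begin{equation*}
    0 < \abs{D\, g(D)} \le D\,(2D)^{\rho - 1} \le M.
  \end{equation*}
  So $\mu$ is a nonzero left eigenvector for $D$, and either $\mu$ or $-\mu$ has positive entries.
\end{proof}

These weights detect whether a word leaves a merge undone, and a single block is enough to reveal this.

\begin{lemma}
  Let $C$ and $\mu$ be as in Lemma~\ref{lem:weights}, and let $w$ be a word that begins with $d$ and does not settle $C$.
  Then $\mu u w \ne \mu w$ for some block $u$.
  \label{lem:witness}
\end{lemma}
\begin{proof}
  There are distinct states $q, q' \in C \cdot w$ and a word $v$ with $q \cdot v = q' \cdot v$.
  Choose a word $v'$ that leads from this common state to a state of $C$ that $w$ maps to $q$, and let $w' = wvv'$.
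  Every state that $w$ maps to $q$ or to $q'$ is mapped to $q$ by $w'w$.
  Since all entries of $\mu$ are positive,
  \begin{equation*}
    (\mu w' w)(q) \ge (\mu w)(q) + (\mu w)(q') > (\mu w)(q).
  \end{equation*}
  By Lemma~\ref{lem:span}, we can write $\mu w' = \sum_i \alpha_i\, \mu u_i$ with blocks $u_i$ and rational numbers $\alpha_i$.
  Comparing the sums of the entries yields $\sum_i \alpha_i = 1$.
  If $\mu u_i w = \mu w$ held for all $i$, we would obtain $\mu w' w = \mu w$, contrary to the inequality above.
\end{proof}

We can now analyze random words.
A \emph{random block} is obtained by choosing $r \in \os{1, \dots, t}$ uniformly and then concatenating $r$ independent, uniformly chosen steps.
Each block occurs with probability at least
\begin{equation*}
  \theta = \frac{1}{t N^{2t}}.
\end{equation*}
Let $R = 4kM^2/\theta$, which is an integer.

\begin{lemma}
  Let $I$ be an $N$-system.
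  Then a product of $2R$ independent random blocks settles $I$ with probability at least $1/2$.
  \label{lem:random}
\end{lemma}
\begin{proof}
  Let $Z$ be the union of all sink components.
  We show that, with good probability, the first $R$ blocks map $I$ into $Z$ and the last $R$ blocks settle every sink component.

  For the first part, we contract the closed set $Z$ to a single state $\bot$.
  The result is again an $N$-system, and $\bot$ is its only state that is fixed by both letters.
  Every state $q$ is mapped to $\bot$ by some word that begins with $d$.
  By Lemma~\ref{lem:span}, the vector $\delta_\bot$ is then a linear combination of unit vectors $\delta_{q \cdot u}$ with blocks $u$, so $q \cdot u = \bot$ for some block $u$.
  Hence, a random block moves any given state into $Z$ with probability at least $\theta$.
  The probability that $R$ blocks fail to map all of $I$ into $Z$ is at most
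  \begin{equation*}
    k(1-\theta)^R \le \frac{k}{\theta R} \le \frac14.
  \end{equation*}

  For the second part, fix a sink component $C$, and let $\mu$ be given by Lemma~\ref{lem:weights}.
  Let $u_1, u_2, \dots$ be independent random blocks, and let $w_r = u_r \cdots u_2 u_1$. Note that new blocks are added on the left.
  Let $\varepsilon_r$ be the probability that $w_r$ does not settle $C$.
  These probabilities do not increase with $r$.

  Since $BA$ is the average of all steps and $\mu BA = \mu$, a random block $u$ satisfies $\E[\mu u] = \mu$.
  For every fixed word $w$, the random vector $\mu u w$ therefore has mean $\mu w$, and
  \begin{equation*}
    \E \norm{\mu u w}^2 = \norm{\mu w}^2 + \E \norm{\mu u w - \mu w}^2.
  \end{equation*}
  All vectors involved have integer entries.
  So if $w$ begins with $d$ and does not settle $C$, then Lemma~\ref{lem:witness} shows that the last term is at least $\theta$.
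  Taking $w = w_r$ and $u = u_{r+1}$ gives
  \begin{equation*}
    \E \norm{\mu w_{r+1}}^2 \ge \E \norm{\mu w_r}^2 + \theta \varepsilon_r \qquad\text{for all $r \ge 1$}.
  \end{equation*}
  On the other hand, $\norm{\mu w}^2 \le M^2$ for every word $w$, because the entries of $\mu w$ are nonnegative and sum to at most $M$.
  Summing over $r = 1, \dots, R$ yields $\theta R\, \varepsilon_R \le M^2$, that is, $\varepsilon_R \le 1/(4k)$.
  There are at most $k$ sink components, so a product of $R$ random blocks settles all of them with probability at least $3/4$.

  Now suppose that $w'$ maps $I$ into $Z$ and that $w''$ settles every sink component.
  Two distinct states of $I \cdot w'w''$ either lie in different sink components, or they both lie in $C \cdot w''$ for some sink component $C$.
  In neither case are they mergeable, so $w'w''$ settles $I$.
\end{proof}

Since a word that has a settling factor is itself settling, we can serve all systems at once by concatenation.

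\begin{lemma}
  There is a word $z \in \os{c,d}^*$ of length $k^{\Oh(s^2)}$ that settles every $N$-system for every rough $N \le k^{2s}$.
  \label{lem:universal}
\end{lemma}
\begin{proof}
  Fix a rough $N \le k^{2s}$, and concatenate $k^2$ independent copies of the random word from Lemma~\ref{lem:random}.
  The result fails to settle a given $N$-system with probability at most $2^{-k^2}$.
  Up to renaming of states, there are at most $k^{2k+1} < 2^{k^2}$ such systems, so some outcome $z_N$ settles all of them.
  Its length is at most $k^2 \cdot 2R \cdot t \cdot 2N$.
  Both $M$ and $1/\theta$ are bounded by $k^{\Oh(s^2)}$, and therefore so is $\abs{z_N}$.
  We let $z$ be the concatenation of the at most $k^{2s}$ words $z_N$.
\end{proof}

Translating back to the alphabet $\Sigma$ gives the main result of this section.

\begin{theorem}
  There is a morphism $h \colon \Sigma^* \to \Sigma^*$, depending only on $k$, with the following properties:
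  \begin{enumerate}[label=(\roman*)]
    \item\label{enum:length} The words $h(a)$ and $h(b)$ are distinct and have the same length $2^{\Oh(k^{2/3}\log k)}$.
    \item\label{enum:permute} Every DFA with at most $k$ states has a set $J$ of states such that each of the words $h(a)$ and $h(b)$ maps all states into $J$ and permutes $J$.
  \end{enumerate}
  \label{thm:morphism}
\end{theorem}
\begin{proof}
  Let $z$ be the word from Lemma~\ref{lem:universal}, and define
  \begin{equation*}
    h(a) = \psi(cdz) \qquad\text{and}\qquad h(b) = \psi(dcz).
  \end{equation*}
  These words begin with different letters. Their common length is at most
  \begin{equation*}
    K(K+1)(\abs{z} + 2) = k^{\Oh(y + s^2)} = 2^{\Oh(k^{2/3}\log k)},
  \end{equation*}
  which proves~\ref{enum:length}.

  Given a DFA, let $I$ be the $N$-system from Lemma~\ref{lem:system}, and let $J = I \cdot z$.
  The words $\psi(cd)$ and $\psi(dc)$ map all states into $I$, so $h(a)$ and $h(b)$ map all states into $J$.
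  Since $z$ settles $I$, every word over $\os{c,d}$ is injective on $J$.
  In particular, $cdz$ and $dcz$ map $J$ injectively into itself, which proves~\ref{enum:permute}.
\end{proof}

\begin{remark}
  The passage to the letters $c$ and $d$ is essential for Lemma~\ref{lem:universal}.
  For $w \in \Sigma^{k-1}$, the minimal DFA for $\Sigma^* w \Sigma^*$ has $k$ states, and a word settles its state set only if it has $w$ as a factor.
  A word over $\Sigma$ that settles every DFA with $k$ states thus has length at least $2^{k-1}$.
\end{remark}

Theorem~\ref{thm:morphism} turns pairs of words that are hard for permutation automata into pairs that are hard for all DFA.

\begin{corollary}
  Let $u, v \in \Sigma^n$ be distinct words that are not separated by any permutation automaton with at most $k$ states.
  Then $h(au)$ and $h(av)$ are distinct words of the same length $(n+1)\, 2^{\Oh(k^{2/3}\log k)}$ that are not separated by any DFA with at most $k$ states.
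  \label{crl:transfer}
\end{corollary}
\begin{proof}
  By Property~\ref{enum:length}, the morphism $h$ is injective and the two words have the stated length.
  Consider a DFA with at most $k$ states and initial state $q_0$, and let $J$ be as in Property~\ref{enum:permute}.
  We define a permutation automaton with state set $J$ and initial state $q_0 \cdot h(a)$ by letting $a$ and $b$ act as $h(a)$ and $h(b)$.
  It does not separate $u$ and $v$, which means that $q_0 \cdot h(au) = q_0 \cdot h(av)$.
\end{proof}

\section{The State Complexity of Separating Words}
\label{sec:separating}

It remains to find short words that no small permutation automaton separates.
The least common multiple of the orders of all permutations of $k$ points is exponential in $k$.
However, the large prime factors of a single order must come from disjoint cycles, so there are only a few of them.
This lets us replace one huge exponent by a short list of much smaller ones.

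\begin{lemma}
  There are positive integers $e_1, \dots, e_m \le 2^{\Oh(k/\log k)}$ with $m = \Oh(\sqrt{k} \log^2 k)$ such that the order of every permutation of at most $k$ points divides one of them.
  \label{lem:cover}
\end{lemma}
\begin{proof}
  Let $x = \lceil 2k/\ln k \rceil$. We call a prime $p$ \emph{large} if $x < p \le k$, and we call a set of large primes \emph{admissible} if its sum is at most $k$.
  Since $x^2 > k$, a cycle length has at most one large prime factor, counted with multiplicity.
  The order of a permutation of at most $k$ points therefore divides $K(x) \prod_{p \in P} p$ for some admissible set $P$.
  An admissible set has at most $k/x \le (\ln k)/2$ elements, so there are at most $(k+1)^{(\ln k)/2} \le \exp(\ln^2 k)$ such sets.

  Choose a random set $T$ by including each large prime $p$ independently with probability $(x/p)^2$.
  Since $\xi^2 \le \exp(\xi)$ for all $\xi \ge 0$, every admissible set $P$ satisfies
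  \begin{equation*}
    \Pr[P \subseteq T] = \prod_{p \in P} (x/p)^2 \ge \prod_{p \in P} \exp(-p/x) \ge \exp(-k/x) \ge k^{-1/2}.
  \end{equation*}
  Let $\lambda(T) = \sum_{p \in T} \ln p$.
  Grouping the primes into the intervals $(2^j x, 2^{j+1} x]$ and using Chebyshev's estimate, we obtain
  \begin{equation*}
    \E\, \lambda(T) \le \sum_{j \ge 0} 4^{-j} \sum_{p \le 2^{j+1} x} \ln p = \Oh(x).
  \end{equation*}
  Conditioning on $P \subseteq T$ increases this expectation by at most $\abs{P} \ln k = \Oh(x)$.
  By Markov's inequality, there is an absolute constant $\kappa$ such that, for every admissible $P$,
  \begin{equation*}
    \Pr[P \subseteq T \text{ and } \lambda(T) \le \kappa x] \ge \frac{1}{2\sqrt{k}}.
  \end{equation*}

  Now take $\lceil 4\sqrt{k} \ln^2 k \rceil$ independent copies of $T$, and discard those with $\lambda(T) > \kappa x$.
  The probability that a given admissible set is contained in none of the remaining copies is at most $\exp(-2\ln^2 k)$.
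  Hence, there is an outcome in which every admissible set is contained in a remaining copy.
  For each of these copies $T$, we put the number $K(x) \prod_{p \in T} p$ on our list.
  It is at most $k^{\pi(x)} \exp(\kappa x) = 2^{\Oh(k/\log k)}$.
\end{proof}

Next, we combine a list of exponents into a single pair of words.
The point of the construction is that each additional exponent only triples the number of powers in the words.

\begin{lemma}
  Let $e_1, \dots, e_m$ be positive integers, and let $e$ be their maximum.
  Then there are distinct words $u, v \in \Sigma^*$ of the same length, at most $2 \cdot 3^m e$, that induce the same permutation in every permutation automaton in which the order of $ab$ divides some $e_i$.
  \label{lem:malcev}
\end{lemma}
\begin{proof}
  We define words $u_i$ and $v_i$ for $0 \le i \le m$.
  Each of them is written as a concatenation of $3^i$ powers of the form $(ab)^j$ or $(ba)^j$ with $1 \le j \le e$.
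  Let $u_0 = ab$ and $v_0 = ba$.
  For $i \ge 1$, let $w_i$ be obtained from $u_{i-1}$ by listing its powers in reverse order and replacing each exponent $j$ by the number $j' \in \os{1, \dots, e_i}$ with $j + j' \equiv 0 \pmod{e_i}$.
  We then set
  \begin{equation*}
    u_i = u_{i-1}\, w_i\, v_{i-1} \qquad\text{and}\qquad v_i = v_{i-1}\, w_i\, u_{i-1}.
  \end{equation*}
  The words $u = u_m$ and $v = v_m$ have the same length, which is at most $2 \cdot 3^m e$.
  They are distinct because they begin with different letters.

  Consider a permutation automaton in which the order of $ab$ divides $e_i$.
  The permutation induced by $ba$ is conjugate to the one induced by $ab$, so its order divides $e_i$, too.
  Thus, $w_i$ acts as the inverse of $u_{i-1}$, and both $u_i$ and $v_i$ act like $v_{i-1}$.
  Once two words $u_\ell$ and $v_\ell$ act in the same way, so do $u_{\ell+1}$ and $v_{\ell+1}$.
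  The claim follows by induction.
\end{proof}

We now have everything that is needed for our main result.

\begin{theorem}
  There are distinct binary words of the same length $2^{\Oh(k/\log k)}$ that are not separated by any DFA with at most $k$ states.
  \label{thm:main}
\end{theorem}
\begin{proof}
  We apply Lemma~\ref{lem:malcev} to the exponents from Lemma~\ref{lem:cover}.
  This gives two distinct words of the same length
  \begin{equation*}
    2^{\Oh(\sqrt{k} \log^2 k)} \cdot 2^{\Oh(k/\log k)} = 2^{\Oh(k/\log k)}
  \end{equation*}
  that are not separated by any permutation automaton with at most $k$ states.
  Corollary~\ref{crl:transfer} turns them into words that are not separated by any DFA with at most $k$ states.
  It increases the length by a factor $2^{\Oh(k^{2/3}\log k)}$, which is absorbed by the bound $2^{\Oh(k/\log k)}$.
\end{proof}

Since the initial state of the DFA is arbitrary, the two words induce the same map for every choice of two transformations of $k$ points.

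\begin{corollary}
  The semigroup $T_k$ satisfies a nontrivial identity in two variables of length $2^{\Oh(k/\log k)}$.
\end{corollary}

Expressing $k$ in terms of the length gives the announced lower bound.

\begin{corollary}
  In the worst case, a DFA needs $\Omega(\log n \log\log n)$ states to separate two distinct binary words of length $n$.
\end{corollary}
\begin{proof}
  Let $\kappa$ be a constant such that the words in Theorem~\ref{thm:main} have length at most $2^{\kappa k/\log k}$.
  For large $n$, let $k = \lfloor \kappa^{-1} \log n \log\log n \rfloor$.
  Then $\log k \ge \log\log n$, so the two words have length at most $n$.
  Appending the same power of $a$ to both, we obtain distinct words of length exactly $n$ that are still not separated by any DFA with at most $k$ states.
  Thus, $\sep(n) > k$.
\end{proof}

Finally, the reduction is not tied to this particular bound.
It shows that if $\sep(n)$ is anywhere near logarithmic, then the ability to merge states does not improve the exponent.

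\begin{corollary}
  Let $1 < \gamma < 3/2$. Then $\sep(n) = \Oh(\log^\gamma n)$ if and only if $\psep(n) = \Oh(\log^\gamma n)$.
\end{corollary}
\begin{proof}
  One direction follows from $\sep(n) \le \psep(n)$.
  For the other, assume that $\sep(n) = \Oh(\log^\gamma n)$, and let $k < \psep(n)$ be sufficiently large.
  By Corollary~\ref{crl:transfer}, we have $k < \sep(n')$ for some $n'$ with $\log n' = \Oh(\log n + k^{2/3} \log k)$.
  Therefore, $k = \Oh\big(\log^\gamma n + (k^{2/3} \log k)^\gamma\big)$.
  The second term is $o(k)$ because $\gamma < 3/2$, and we conclude that $k = \Oh(\log^\gamma n)$.
\end{proof}

\end{document}
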